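\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{introthm}{Theorem}
\newtheorem*{counterexample}{Counterexample}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Strat}{Strat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathbb{I}}
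\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\bar{\mathbb{F}}_p}
\newcommand{\Oh}{\mathscr{O}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title[Rigidity of the monodromy in large characteristic]{Rigidity of the monodromy in families of stratified bundles in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study families of stratified bundles on a fixed smooth projective variety in characteristic $p$. Over $\Fbar$ the equicharacteristic $p$-curvature conjecture can fail for such a family, by an example of Laszlo. We prove that this happens only in small characteristic: if $p$ is large in terms of the rank and of the genus of a curve section, the semisimplification does not vary at all. Under the same assumption we prove de Jong's conjecture for $\ell=p$ and the finiteness conjecture of Moon and Taguchi for everywhere unramified representations. On curves we deduce that irreducible unramified mod $p$ representations are automorphic. These results come from a lower bound for the height of a Frobenius pullback.
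\end{abstract}
\maketitle

\section{Introduction}
The $p$-curvature conjecture of Grothendieck and Katz says that finite monodromy of a flat connection can be detected on its reductions modulo primes. It has a geometric counterpart, in which the primes are replaced by the closed points of a variety $S$: if all closed members of a family of differential equations over $S$ have finite monodromy, does the generic member have finite monodromy too? In characteristic zero it does, by theorems of Andr\'e \cite[Prop.~7.1.1]{And} and Hrushovski \cite{Hru}.

Esnault and Langer \cite{EL} posed the question over an algebraically closed field $k$ of characteristic $p$, for stratified bundles on a smooth projective family. They answered it positively when $k\neq\Fbar$ and the monodromy groups have order prime to $p$. Battiston \cite{Bat} allowed a bounded power of $p$ in the orders, and removed all conditions on them for uncountable $k$. Over $\Fbar$, the case closest to the arithmetic conjecture, the answer is negative even when the variety does not move \cite[Cor.~4.3]{EL}. The reason is an example of Laszlo \cite{Las}. On a curve of genus two over $\F_2$, he found a line in the moduli space of rank two bundles that is fixed pointwise by the square of Frobenius.

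Laszlo's example was the answer to a question of de Jong. For a normal variety $X_0$ over $\F_q$ and a prime $\ell\neq p$, de Jong \cite{dJ} conjectured that continuous representations $\pi_1(X_0)\to\GL_r(\F_\ell((t)))$ have finite image on the geometric fundamental group; see \cite{BK,Gai} for the main results on this. Laszlo's line shows that the statement is false for $\ell=p$, even if $X_0$ is projective. Yang \cite{Yan}, who found more examples in characteristic two, records de Jong's expectation that they are rare. Recently Luo and Xu \cite{LX} constructed, for every $p$, projective curves with infinitely many geometrically distinct unramified representations in $\GL_2(\Fbar)$. This disproves the finiteness conjecture of Moon and Taguchi \cite{MT} for $\ell=p$, and almost all of these representations have no unramified lift to characteristic zero. The positive results we know of for $\ell=p$ all restrict the representation, for instance to have solvable image \cite{MT} or to be liftable \cite{LX}.

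\medskip

In this article we show that these failures occur only when $p$ is small compared to the genus and the rank. A \emph{curve section} of a smooth projective variety $X$ is a curve obtained from $X$ by repeatedly passing to a smooth ample divisor; a curve is its own curve section. We define an integer $p_0(g,r)$, depending only on $g$ and $r$, for which the three theorems below hold.

\begin{introthm}[See Theorem~\ref{families}]\label{one}
Let $k$ be algebraically closed of characteristic $p\geq p_0(g,r)$, and let $X$ be a smooth projective $k$-variety with a curve section of genus $g$. Let $S$ be a $k$-variety and $\E$ a stratified bundle of rank $r$ on $X\times S$ relative to $S$. Then the semisimplification of $\E_s$ is the same at all geometric points $s$ of $S$. If one fiber has finite monodromy, then so do all fibers, including the geometric generic one.
\end{introthm}

Thus for constant families the question of Esnault and Langer has a positive answer in large characteristic, also over $\Fbar$ and with no condition on the monodromy groups. Moreover one fiber is enough, which is false in characteristic zero already in rank one. On the arithmetic side we obtain a uniform version of de Jong's conjecture.

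\begin{introthm}[See Theorem~\ref{dejong}]\label{two}
Let $X_0$ be a smooth projective variety over $\F_q$ such that $X=X_0\otimes\Fbar$ is connected and has a curve section of genus $g$. Assume $p\geq p_0(g,r)$. Then a single finite \'etale cover of $X$ trivializes all continuous representations $\pi_1(X_0)\to\GL_r(L)$, where $L$ runs through the finite and the local fields of characteristic $p$.
\end{introthm}

In particular the conjectures of de Jong and of Moon and Taguchi hold for these representations. An argument of de Jong and Abe's Langlands correspondence then give the unramified analogue of Serre's modularity conjecture for $\ell=p$.

\begin{introthm}[See Theorem~\ref{serre}]\label{three}
Let $C_0$ be a smooth projective curve of genus $g$ over $\F_q$, with $p\geq p_0(g,r)$. Every irreducible continuous representation $\pi_1(C_0)\to\GL_r(\Fbar)$ lifts to a representation of $\pi_1(C_0)$ in characteristic zero, and arises from an everywhere unramified cusp form.
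\end{introthm}

Some bound on $p$ is needed by the examples above. It has to grow at least linearly with the genus.

\begin{counterexample}[See Proposition~\ref{example}]
For every odd prime $p$ there is a curve of genus $p$ on which the conclusions of Theorems~\ref{one} and~\ref{two} fail in rank two.
\end{counterexample}

Our proof gives no explicit value for $p_0(g,r)$. It also does not treat families in which the variety itself moves: for non-isotrivial families over $\Fbar$ we leave the question of Esnault and Langer open in large characteristic.

\medskip

The three theorems follow from one inequality, Theorem~\ref{expansion}. A one-parameter family of semistable bundles on a curve has a height, which vanishes exactly when the family is constant in moduli. (In rank one, heights were already used in \cite{EL}, following Raynaud.) Frobenius pullback multiplies the height by $p$, but it may create unstable fibers. Removing these lowers the height again, and in Laszlo's example it cancels the whole gain. We prove that the loss is at most a factor independent of $p$.

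The point is that a Frobenius pullback carries a connection. In characteristic zero, connections on a fixed stable bundle cannot degenerate to a connection on an unstable one. This is a case of a closedness conjecture of Simpson \cite{Sim2}, proved by Dimakis and Schulz \cite{DS} in rank two and by Hu \cite{Hu} in general; we give a short algebraic proof of the case we need. The Nullstellensatz turns this qualitative fact into an inequality of heights, which persists modulo all large primes.

\begin{notation}
Varieties are integral, and $k$ is an algebraically closed field. The letter $C$ denotes a smooth projective connected curve. Stability and semistability are meant in the slope sense and over an algebraic closure. We write $\pi_1$ for the \'etale fundamental group and omit base points.
\end{notation}

\section{Stratified bundles on projective varieties}
Let $k$ have characteristic $p$, let $X$ be a smooth projective $k$-variety and $S$ a $k$-scheme. We write $F$ for the relative Frobenius morphisms $X^{(n)}\to X^{(n+1)}$ and for their base changes to $S$. So $F$ never acts on the parameters. The category $\Strat(X_S/S)$ consists of vector bundles on $X_S=X\times S$ with an action of $\D_{X_S/S}$. By a theorem of Katz, an object $\E$ is the same as a sequence of vector bundles $E_n$ on $X^{(n)}_S$ with isomorphisms $F^*E_{n+1}\simeq E_n$; see \cite[Thm.~1.3]{Gie} and \cite[\S1]{EL}.

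Suppose that $S$ is the spectrum of an algebraically closed field. Then $\Oh$-coherent $\D$-modules are locally free and form a Tannakian category. We write $\I$ for its unit and $\E^{\rm ss}$ for the semisimplification of $\E$. We call $\E$ \emph{finite} if its monodromy group is finite or, equivalently, if it becomes trivial on a finite \'etale cover \cite[Lemma~1.1]{EL}. We use three known facts.
\begin{itemize}
\item[(A)] If $E_n\simeq E'_n$ for infinitely many $n$, then $\E\simeq\E'$ \cite[Prop.~1.7]{Gie}.
\item[(B)] The $E_n$ have numerically trivial Chern classes, and $\E$ is simple if and only if $E_n$ is stable for all large $n$ \cite[\S2]{EM}.
\item[(C)] Restriction to a curve section is fully faithful and preserves simple objects \cite[Thm.~3.5]{ES}.
\end{itemize}
By (A), (B) and the invariance of $\pi_1(X)$, neither simplicity nor finiteness is affected by an extension of algebraically closed fields.

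The next two lemmas are well known; compare \cite[\S1]{EL} for the second.

\begin{lemma}\label{ss}
A stratified bundle $\E$ on $X$ is finite if and only if $\E^{\rm ss}$ is finite.
\end{lemma}
\begin{proof}
Subquotients of finite objects are finite. For the converse, by passing to covers and by induction on the rank, it is enough to trivialize an extension of $\I$ by $\I$. The classes $e_n\in H^1(X^{(n)},\Oh)$ of such an extension satisfy $F^*e_{n+1}=e_n$. They therefore lie in the subspace on which Frobenius is bijective, which is spanned by $H^1_{\text{\'et}}(X^{(n)},\F_p)$. So all of them vanish on the maximal elementary abelian $p$-cover, and (A) applies.
\end{proof}

Suppose that $X$ comes from a variety $X_0$ over $\F_q$, where $q=p^a$. Then $X^{(an)}=X$, and we write $V=(F^a)^*$. This is the pullback along the product of the $q$-Frobenius of $X_0$ with the identity of the parameters.

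\begin{lemma}\label{periodic}
Let $k=\Fbar$ and let $A$ be a vector bundle on $X$ with $V^mA\simeq A$ for some $m\geq1$. Then $A$ is trivial on a finite \'etale cover. A stratified bundle with $E_{amn}\simeq A$ for all $n$ is finite.
\end{lemma}
\begin{proof}
After replacing $q$ by a power, $m=1$ and both $A$ and the isomorphism are defined over $\F_q$. By Lange and Stuhler \cite{LS}, $A$ is then trivialized by a finite \'etale cover $Y_0\to X_0$. As $Y_0^{(an)}=Y_0$, the second claim follows from (A).
\end{proof}

\section{The height of a family of bundles}
In this section $k$ has any characteristic. Fix a curve $C$ of genus $g$ and a rank $r$, and let $M$ be the moduli space of semistable bundles of rank $r$ and degree zero on $C$. A \emph{family} over a $k$-scheme $T$ is a vector bundle $\cE$ of rank $r$ on $C\times T$ whose fibers $\cE_t$ have degree zero. For a bundle $N$ on $C$ put
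\[\cL_N(\cE)=\big(\det R\,\mathrm{pr}_{T*}(\cE\otimes N)\big)^{-1}.\]
If $N$ has slope $g-1$, this line bundle has a canonical section, which vanishes exactly at the points $t$ where $\cE_t\otimes N$ has nonzero cohomology. By a theorem of Faltings \cite[\S I]{Fal}, \cite{Ses}, a bundle $E$ is semistable if and only if $E\otimes N$ has no cohomology for some $N\neq0$.

\begin{definition}
A \emph{theta system} consists of bundles $N_0,\dots,N_n$ on $C$ of slope $g-1$ and of the same rank $\nu$, together with exact sequences of bundles $0\to N'\to N_i\to N''\to0$ whose outer terms do not depend on $i$. We require that for every semistable $E$ of rank $r$ and degree zero, some $E\otimes N_i$ has no cohomology.
\end{definition}

\begin{lemma}
Theta systems exist.
\end{lemma}
\begin{proof}
The bundles $E$ form a bounded family, and the vanishing of cohomology is an open condition. So finitely many $N$ suffice in Faltings' theorem. Taking direct sums, we may give them the same rank $\nu'$.

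Fix a line bundle $D$ of degree $2\nu'(g-1)$. Given $E$ and a suitable $N$, the $\xi\in\Pic^0(C)$ for which $E\otimes N\otimes\xi$ has no cohomology form a dense open set. Every element of the divisible group $\Pic^0(C)$ is a product of two elements $\xi,\xi'$ of this set. So we can arrange that $(N\otimes\xi)\oplus(N\otimes\xi')$ has determinant $D$. Using boundedness again, we obtain finitely many $N_i$ of rank $\nu=2\nu'$ and determinant $D$.

For large $m$ each $N_i(m)$ is globally generated, hence has a trivial subbundle of rank $\nu-1$. Take $N'=\Oh(-m)^{\nu-1}$ and $N''=D(m(\nu-1))$.
\end{proof}

Fix a theta system. The exact sequences identify each $\cL_{N_i}(\cE)$ with $\cL(\cE)=\cL_{N'}(\cE)\otimes\cL_{N''}(\cE)$, compatibly with isomorphisms of families and with base change. We obtain sections $\theta_0,\dots,\theta_n$ of $\cL(\cE)$ whose common zeros are the points with unstable fiber. In particular a semistable bundle $E$ over a field $K\supset k$ defines a point $\theta(E)\in\PP^n(K)$.

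Now let $T$ be a smooth projective curve with function field $K$. We put
\[h(\cE)=-\deg\ch_2(\cE).\]
For $N$ of slope $g-1$, Grothendieck--Riemann--Roch gives $\deg\cL_N(\cE)=\operatorname{rk}(N)\,h(\cE)$. Taking $N$ of rank one shows that $h(\cE)$ is an integer. A \emph{model} of a bundle $E$ on $C_K$ is a family over $T$ with generic fiber $E$. For a point of $\PP^n(K)$, we write $\deg$ for the degree of the pullback of $\Oh(1)$ to $T$.

\begin{lemma}\label{height}
Let $E$ be a semistable bundle of rank $r$ and degree zero on $C_K$.
\begin{itemize}
\item[i)] Every model $\cE$ of $E$ satisfies
\begin{equation}\label{decomp}
\nu\,h(\cE)=\deg\theta(E)+\sum_{t\in T(k)}\min_i\ord_t\theta_i .
\end{equation}
\item[ii)] The \emph{height} $h(E)=\deg\theta(E)/\nu$ is the minimum of $h(\cE)$ over all models. It is attained exactly by the models with semistable fibers. In particular it is a nonnegative integer, independent of the theta system.
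\item[iii)] We have $h(E)=0$ if and only if the point of $M(K)$ defined by $E$ is $k$-rational.
\end{itemize}
\end{lemma}
\begin{proof}
The $\theta_i$ generate a subsheaf of $\cL(\cE)$ isomorphic to the pullback of $\Oh(1)$, which gives (i). By Langton's theorem \cite{Lgt} there is a model with semistable fibers, which gives (ii). Part (iii) is the ampleness of the theta line bundle on $M$; see \cite[Thm.~I.4]{Fal} and \cite{Ses}.
\end{proof}

In characteristic $p$, the map $F\colon C\times T\to C^{(1)}\times T$ is finite of degree $p$. Hence every family $\cE$ on $C^{(1)}\times T$ satisfies
\begin{equation}\label{timesp}
h(F^*\cE)=p\,h(\cE).
\end{equation}

\section{A counterexample in genus $p$}
Before bounding the sum in \eqref{decomp}, we show that it can absorb the whole factor $p$ in \eqref{timesp}. As in \cite{Yan}, the family is found among bundles invariant under a cyclic group.

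Let $p$ be odd and $k=\Fbar$. Let $C_0$ be the smooth projective curve over $\F_p$ with equation
\[y^{p+1}=x(x-1)/(x+1),\]
and $C=C_0\otimes k$. The map $\pi=x\colon C\to\PP^1$ is cyclic of degree $p+1$. It is totally ramified over $(a_1,\dots,a_4)=(0,1,-1,\infty)$ and \'etale elsewhere, so $C$ has genus $p$. Let $b_i$ be the point over $a_i$, put $B=\sum b_i$, and let $V=F^*$.

\begin{proposition}\label{example}
Let $S=\PP^1\smallsetminus\{0,1,-1,\infty\}$. There is a family $\cE$ of rank two on $C\times\PP^1$, with semistable fibers and $h(\cE)=1$, such that $V^2\cE\simeq\cE$ over $S$. It underlies an object of $\Strat(C_S/S)$ whose closed fibers are finite and whose geometric generic fiber is not. The conclusion of Theorem~\ref{two} fails for $C_0\otimes\F_{p^2}$.
\end{proposition}
\begin{proof}
Let $W$ be a rank two bundle on $\PP^1$ with a line $\ell_i$ in its fiber at each $a_i$. Near $a_i$ choose a basis $e_1,e_2$ with $e_1$ spanning $\ell_i$. Let $z$ and $u$ be uniformizers at $a_i$ and $b_i$, defined over $\F_p$. We modify $W$ and $\pi^*W$ at these points by
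\[W^+=\langle z^{-1}e_1,e_2\rangle,\qquad \ell_i^+=\langle e_2\rangle,\qquad E(W,\ell)=\langle u^{-1}e_1,e_2\rangle\supset\pi^*W.\]
These constructions also make sense in families. Applying $+$ twice gives $(W,\ell)\otimes\Oh(4)$. If $W$ is trivial we can take $e_1,e_2$ constant along $\PP^1$. Then $VE(W,\ell)$ is generated by $u^{-p}e_1$ and $e_2$. Since $z$ vanishes to order $p+1$ at $b_i$, we get
\begin{equation}\label{hecke}
VE(W,\ell)\simeq E(W^+,\ell^+)(-B).
\end{equation}
Now take $W=\Oh^2$ and $\ell=(0,1,-1,s)$ with $s\in\PP^1$, and put $\cE=E(W,\ell)(-2b_1)$.

If a fiber $E(W,\ell)$ were unstable, its destabilizing subbundle would be Galois invariant. It would then be the saturation of $\pi^*J$ for a line subbundle $J\subset W$, and its degree would be
\[(p+1)\deg J+\#\{i\mid J(a_i)=\ell_i\}.\]
No three of the $\ell_i$ coincide and $p+1\geq4$, so this is at most $2$, the slope of $E(W,\ell)$. Hence all fibers are semistable. The quotient $E(W,\ell)/\pi^*W$ is the sum of the $\ell_i$, supported on the curves $b_i\times\PP^1$. Their degrees are $0,0,0,-1$, so $h(\cE)=1$. In particular the map $\PP^1\to M$ is not constant.

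A section of $W^+(-3)$ is a map $\Oh(-1)\to\Oh^2$ whose value at $a_i$ lies in $\ell_i$. If such a map is nonzero, then either three of the $\ell_i$ coincide or an automorphism of $\PP^1$ sends each $a_i$ to $\ell_i$. Both are excluded for $s\in S$. So over $S$ the degree zero bundle $W^+(-2)$ is trivial on each fiber. It is then trivial, because $\Oh(S)$ is a principal ideal domain. We may therefore apply \eqref{hecke} twice. With $\Lambda=\pi^*\Oh(2)(-B)$ this gives
\[V^2E(W,\ell)\simeq E(W,\ell)\otimes\Lambda^{p+1}.\]
Since $\pi^*\Oh(1)\simeq\Oh((p+1)b_i)$ for each $i$, we have $\Lambda^{p+1}\simeq\Oh(2(p^2-1)b_1)$. Hence $V^2\cE\simeq\cE$ over $S$.

Setting $E_{2n}=\cE$ defines a relative stratified bundle, whose closed fibers are finite by Lemma~\ref{periodic}. Bundles trivialized by a given Galois cover come from representations of its Galois group. So they define only finitely many points of $M$, all $k$-rational. It follows that the generic fiber is not finite, and that no single cover trivializes all closed fibers. By \cite[Prop.~4.1.1]{Kat}, each closed fiber comes from a representation of $\pi_1(C_0\otimes\F_{p^2})$ over a finite field. This proves the last claim.
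\end{proof}

\section{The main inequality}
We start with the statement in characteristic zero. Its proof is a localized form of the vanishing of the Chern classes of a bundle with a connection.

\begin{lemma}\label{closed}
Let $k$ have characteristic zero, $R=k[[t]]$ and $L=k((t))$. Let $\cF$ be a family on $C_R$ that admits a connection relative to $R$. Assume that $\cF_L\simeq G_L$ for a semistable bundle $G$ on $C$. Then the special fiber of $\cF$ is semistable.
\end{lemma}
\begin{proof}
Choose $m$ with $t^mG_R\subset\cF\subset t^{-m}G_R$. On $C\times\PP^1$, let $\cH$ be the inverse image of $\cF/t^mG_R$ in $G\boxtimes\Oh(m\cdot0)$. This is a vector bundle. It restricts to $\cF$ on $C_R$ and is the pullback of $G$ away from $C\times0$. By Lemma~\ref{height}(ii) it is enough to show that $h(\cH)=0$.

Let $\Omega'$ and $\Omega''$ be the pullbacks of $\Omega^1_C$ and $\Omega^1_{\PP^1}$. The Atiyah class of $\cH$ has two components
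\[a'\in H^1(\mathcal{E}nd\,\cH\otimes\Omega'),\qquad a''\in H^1(\mathcal{E}nd\,\cH\otimes\Omega'').\]
They are the obstructions to connections in the two directions. Computing $\ch_2$ from the Atiyah class \cite{Ati}, we find that $\tr(a'\cup a'')\in H^2(\Omega^2)=k$ equals $\pm h(\cH)$.

The trivial connection in the direction of $\PP^1$ on the pullback of $G$ is a meromorphic connection on $\cH$. Its poles are bounded by a divisor $D=e\,(C\times0)$. So $a''$ becomes zero in $H^1(\mathcal{E}nd\,\cH\otimes\Omega''(D))$. That is, $a''=\delta(b)$ for a section $b$ of $\mathcal{E}nd\,\cH\otimes\Omega''(D)|_D$, where $\delta$ is the connecting map. Hence
\[a'\cup a''=\pm\delta(a'|_D\cup b).\]
But $a'|_D$ is the obstruction to a connection on $\cF/t^e\cF$ relative to $R/t^e$, and it vanishes by hypothesis. Thus $h(\cH)$ is zero in $k$, and therefore in $\Z$.
\end{proof}

The next lemma makes such statements quantitative and transfers them to large characteristic. Let $A$ be a finitely generated $\Z$-algebra and $P$ an $A$-scheme of finite type. Let $\theta_0,\dots,\theta_n$ be sections of a line bundle on $P$ with no common zero on an open subset $U$. They define a map $\theta\colon U\to\PP^n_A$. An \emph{arc} is a morphism $\gamma\colon\Spec R\to P$, with $R$ a discrete valuation ring, that sends the generic point into $U$. We put $\ord\gamma=\min_i\ord\gamma^*\theta_i$. We write $\theta_\gamma\colon\Spec R\to\PP^n_A$ for the extension of $\theta\circ\gamma$.

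\begin{lemma}\label{loj}
Assume that $\ord\gamma=0$ whenever $R=\kappa[[t]]$, with $\kappa$ algebraically closed of characteristic zero, and $\theta_\gamma$ is a constant $\kappa$-point. Then there are integers $d$ and $p_1$ with the following property. For every point $y\in\PP^n_A$ of residue characteristic at least $p_1$ there is a form $f\in A[x_0,\dots,x_n]$ of degree at most $d$ such that $f(y)\neq0$ and
\[\ord\gamma\leq\ord\theta_\gamma^*f\]
for all arcs $\gamma$ for which $\theta_\gamma$ sends the generic point to $y$.
\end{lemma}
\begin{proof}
We prove the claim for the points $y$ of a closed subset $Y\subset\PP^n_A$, by Noetherian induction. We may assume that $Y$ is integral, with generic point $\eta$. If $\eta$ has positive characteristic, we take $p_1$ larger than it. So assume that $\eta$ has characteristic zero.

Let $\Gamma\subset P\times_AY$ be the reduced closure of the graph of $\theta$ over $Y$. Let $D\subset\Gamma$ be the common zero locus of the $\theta_i$. We claim that $D$ has no point over $\eta$. The graph is dense in the fiber $\Gamma_\eta$, and it stays dense over the algebraic closure $\kappa$ of the residue field of $\eta$. A $\kappa$-point of $D_\eta$ would therefore lie on an irreducible curve in $\Gamma_\eta\otimes\kappa$ that meets the graph. Normalizing and completing this curve would give an arc with $\theta_\gamma$ constant and $\ord\gamma>0$, against the hypothesis.

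The image of $D$ in $Y$ is constructible and misses $\eta$. Hence some form $f$ vanishes on it but not at $\eta$. The scheme $\Gamma$ is Noetherian. So after replacing $f$ by a power, $f$ lies locally on $\Gamma$ in the ideal generated by the $\theta_i$. If $\theta_\gamma$ sends the generic point into $Y$, then $(\gamma,\theta_\gamma)$ factors through $\Gamma$, and so $\ord\gamma\leq\ord\theta_\gamma^*f$. This settles the points of $Y$ with $f(y)\neq0$. The remaining ones form a smaller closed subset.
\end{proof}

We write $\mu_{\max}$ for the largest slope of a subbundle.

\begin{proposition}\label{connections}
Given $g$ and $r$, there are integers $c$ and $p_1$ such that the following holds in characteristic $p\geq p_1$. Let $C$ be a curve of genus $g$ and $T$ a smooth projective curve over $k$. Let $\cF$ be a family of rank $r$ on $C\times T$ that admits a connection relative to $T$. Assume that $\mu_{\max}(\cF_t)\leq2gr$ for all $t$ and that the generic fiber $\cF_K$ is stable. Then
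\[h(\cF)\leq c\,h(\cF_K).\]
\end{proposition}
\begin{proof}
All curves of genus $g$ are geometric fibers of one smooth projective family $\mathcal C\to B$, with $B$ of finite type over $\Z$. For instance, take the smooth curves of degree $2g+1$ and genus $g$ in $\PP^{g+1}$. We argue by Noetherian induction on $B$. By Chevalley's theorem we may assume that $B=\Spec A$ is integral, and we may replace it by any integral affine scheme of finite type that dominates it. If $A$ has positive characteristic we just enlarge $p_1$. So let $A$ have characteristic zero.

\emph{The parameter space.} Bundles of rank $r$ and degree zero with $\mu_{\max}\leq2gr$ form a bounded family. Choose $m$ such that their twists by $\Oh(m)$ are globally generated and have no $H^1$. Let $Q\to B$ be the corresponding Quot scheme of locally free quotients of a sum of copies of $\Oh(-m)$. Let $P\to Q$ be the scheme of relative connections on the universal bundle. It is affine and of finite type over $Q$; compare \cite[\S3]{Sim1}. Every family of such bundles with a relative connection over a local ring is pulled back from $P$.

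Choose a theta system on the geometric generic fiber of $\mathcal C\to B$. After replacing $B$, its bundles and exact sequences extend to $\mathcal C$. They give a line bundle with sections $\theta_0,\dots,\theta_n$ on $Q$, and hence on $P$. The set of semistable points of $Q$ where all $\theta_i$ vanish is constructible and has empty generic fiber. After shrinking $B$ it is empty, so we have a theta system on every geometric fiber. Let $U\subset P$ be the open set where the underlying bundle is stable.

\emph{The hypothesis of Lemma~\ref{loj}.} Let $\gamma$ be an arc over $\kappa[[t]]$, in characteristic zero, with $\theta_\gamma$ constant. It lies over a point $b\in B(\kappa)$. It defines a family $\mathcal G$ with a connection on $\mathcal C_b\otimes\kappa[[t]]$, whose generic fiber is stable. Let $Z$ be the fiber of $\theta$ in the stable locus of $Q_b$ that contains the image of the generic point. Over any irreducible curve in $Z$ the universal bundle has height zero. By Lemma~\ref{height}(iii), the map $Z\to M$ contracts all curves, so its image is finite.

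Hence the generic fiber of $\mathcal G$ has the same moduli point as a stable bundle $G$ on $\mathcal C_b$. The two are then isomorphic over $\kappa((t))$, because Hom commutes with field extensions. By Lemma~\ref{closed} the special fiber of $\mathcal G$ is semistable. This means that $\ord\gamma=0$.

\emph{Conclusion.} Let $d$ and $p_1$ be given by Lemma~\ref{loj}. Let $\cF$ be as in the statement, with $C=\mathcal C_b$ for some $b\in B(k)$. Let $y\in\PP^n_A$ be the point underlying $\theta(\cF_K)$, and let $f$ be the form attached to $y$. Through $b$ it becomes a form over $k$ that does not vanish at $\theta(\cF_K)$. For each $t\in T(k)$, the restriction of $\cF$ to $\Oh_{T,t}$, with its connection, comes from an arc in $P$. Therefore
\[\sum_t\min_i\ord_t\theta_i\leq\sum_t\ord_tf\leq d\,\deg\theta(\cF_K),\]
where $f$ is viewed as a section of the pullback of $\Oh(\deg f)$ to $T$. By \eqref{decomp} we can take $c=d+1$.
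\end{proof}

Choose $c$ and $p_1$ that work for all ranks up to $r$, and define
\[p_0(g,r)=\max\{p_1,\,2c,\,r+1\}.\]

\begin{theorem}\label{expansion}
Let $C$ be a curve of genus $g$ over $k$, of characteristic $p\geq p_0(g,r)$. Let $K$ be the function field of a curve over $k$. Let $E$ be a bundle of degree zero and rank at most $r$ on $C^{(1)}_K$ such that $F^*E$ is stable. Then $E$ is stable and
\[h(F^*E)\geq\frac pc\,h(E)\geq2\,h(E).\]
\end{theorem}
\begin{proof}
A subbundle of $E$ of nonnegative degree pulls back to one of $F^*E$, so $E$ is stable. Let $\cE$ be a model of $E$ with semistable fibers. The family $\cF=F^*\cE$ carries the canonical connection relative to $T$.

Let $G'$ be a proper nonzero step of the Harder--Narasimhan filtration of a fiber $G=F^*\cE_t$. It has positive degree, so by Cartier descent it is not preserved by the connection. This gives a nonzero linear map $G'\to(G/G')\otimes\Omega^1_C$. Hence consecutive slopes of the filtration differ by at most $2g-2$, and $\mu_{\max}(G)\leq2g\operatorname{rk}G$. Now \eqref{timesp} and Proposition~\ref{connections} give $p\,h(E)=h(\cF)\leq c\,h(F^*E)$.
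\end{proof}

\section{The main theorem}
In this section $X$ is a smooth projective $k$-variety with a curve section $C$ of genus $g$, and $p\geq p_0(g,r)$. We first treat the generic fiber of a family.

\begin{theorem}\label{generic}
Let $K$ be a finitely generated extension of $k$, and let $\E\in\Strat(X_K/K)$ have rank at most $r$. Then over a finite extension $K'$ of $K$ the object $\E$ has a filtration with graded pieces $\A_i\otimes_kK'$, where the $\A_i\in\Strat(X/k)$ are simple.
\end{theorem}
\begin{proof}
Subobjects and morphisms over $\bar K$ are determined by subsheaves and maps of the underlying bundles. So they are defined over finite extensions of $K$. We may therefore assume that $\E_{\bar K}$ is simple, and we must show that it comes from $k$. By (B), $E_n$ is stable for all $n$ larger than some $n_0$. It then defines a $\bar K$-point $[E_n]$ of the moduli scheme of stable sheaves on $X^{(n)}$ \cite{Lan}.

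It is enough to show that these points are $k$-rational. Indeed, in that case $E_n\otimes\bar K\simeq A_n\otimes\bar K$ for stable bundles $A_n$ on $X^{(n)}$. The bundles $F^*A_{n+1}$ and $A_n$ are isomorphic over $\bar K$, hence over $k$. So the $A_n$ define a stratified bundle $\A$, and $\E_{\bar K}\simeq\A_{\bar K}$ by (A).

Suppose first that $X=C$; we may assume $K\neq k$. Let $k'$ be an algebraically closed field between $k$ and $\bar K$ over which $\bar K$ has transcendence degree one. Then $Kk'$ is the function field of a curve over $k'$. For the corresponding heights, Theorem~\ref{expansion} gives
\[h(E_n)\geq2\,h(E_{n+1})\qquad(n>n_0).\]
Heights are nonnegative integers, so they vanish for large $n$. By Lemma~\ref{height}(iii), $E_n$ comes from $k'$ for large $n$. Pulling back by Frobenius, the same holds for all $n>n_0$. Any element of $\bar K\smallsetminus k$ is part of a transcendence basis, so the intersection of all the fields $k'$ is $k$. Hence $[E_n]$ is $k$-rational.

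In general, the restriction of $\E_{\bar K}$ to $C$ is simple by (C), so it comes from $k$. It is thus isomorphic to its conjugates under $\Aut(\bar K/k)$. By the full faithfulness in (C), the same is true of $\E_{\bar K}$. The points $[E_n]$ are therefore fixed by $\Aut(\bar K/k)$, whose fixed field is $k$.
\end{proof}

\begin{theorem}\label{families}
Let $S$ be a $k$-variety and let $\E\in\Strat(X_S/S)$ have rank at most $r$. There is a semisimple $\A\in\Strat(X/k)$ such that
\[\E_s^{\rm ss}\simeq\A\otimes_k\Omega\]
for every geometric point $s\colon\Spec\Omega\to S$. If one geometric fiber of $\E$ is finite, then all are.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{generic} to the generic fiber, and put $\A=\bigoplus\A_i$. This proves the first claim over the generic point of $S$. Any other point of $S$ is the center of a discrete valuation ring $R$ with fraction field $K'$. Let $\kappa$ be its residue field.

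Intersect the filtration of $\E_{K'}$ with $\E_R$. The graded pieces $Q_i$ are $\Oh$-coherent $\D$-modules, flat over $R$. So the $Q_i\otimes\kappa$ are the graded pieces of a filtration of $\E_\kappa$, and they are stratified bundles of the same ranks as the $\A_i$. Multiply the isomorphism $\A_i\otimes K'\simeq Q_i\otimes K'$ by a suitable power of a uniformizer. It then extends to a horizontal map $\A_i\otimes R\to Q_i$ that is nonzero on the special fiber. As $\A_i\otimes\bar\kappa$ is simple and the ranks agree, this map is an isomorphism on the special fiber.

This proves the first claim over $\bar\kappa$, and hence over $\Omega$ by (A). The second claim follows from Lemma~\ref{ss}.
\end{proof}

\begin{remark}
At closed points, the theorem implies that the monodromy group modulo its largest normal unipotent subgroup is constant. The unipotent part can jump. For example, multiply a nontrivial extension of $\I$ by $\I$ by a parameter $s$ and let $s$ tend to zero.
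\end{remark}

Battiston observed that a finite stratified bundle is defined over a finitely generated field \cite[Lemma~3.5]{Bat}. In large characteristic there is a converse.

\begin{corollary}
Let $k=\Fbar$, let $X$ come from $X_0/\F_q$, and let $K$ be a finitely generated extension of $\F_q$. Then every stratified bundle $\E$ of rank at most $r$ on $X_0\otimes K$, relative to $K$, is finite over $\bar K$.
\end{corollary}
\begin{proof}
By Lemma~\ref{ss} we may enlarge $K$ and assume that $\E_{\bar K}$ is simple. By Theorem~\ref{generic} it comes from some $\A=(A_n)$ over $k$. Write $q=p^a$. For large $n$, the points $[E_{an}]$ lie in one moduli scheme of finite type over $\F_q$, by (B). They are rational over the finite field $K\cap k$. So some bundle occurs infinitely often among the $A_{an}$. Since $VA_{a(n+1)}\simeq A_{an}$, the whole sequence is periodic, and Lemma~\ref{periodic} applies.
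\end{proof}

\section{Representations of the arithmetic fundamental group}
From now on $k=\Fbar$. Let $C_0$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, put $C=C_0\otimes k$, and assume $p\geq p_0(g,r)$.

\begin{lemma}\label{fixed}
For each $m\geq1$, there are only finitely many stable bundles $A$ on $C$ of degree zero and rank at most $r$ with $V^mA\simeq A$. No new ones appear over an algebraically closed extension of $k$.
\end{lemma}
\begin{proof}
Let $A$ be such a bundle over an algebraically closed extension of $k$. The bundle and the isomorphism are defined over a finitely generated extension of $k$. Over that field $A$ underlies a periodic stratified bundle, which is geometrically simple by (B). By Theorem~\ref{generic}, $A$ comes from $k$.

On the stable locus of a Quot scheme, the condition that $V^mA$ is stable and has a nonzero map to $A$ is locally closed. So the bundles in question form a constructible subset of the moduli space. We have just shown that all points of this subset are closed. Hence it is finite.
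\end{proof}

\begin{theorem}\label{dejong}
Let $X_0$ be a smooth projective variety over $\F_q$ such that $X=X_0\otimes k$ is connected and has a curve section of genus $g$. Assume $p\geq p_0(g,r)$. Then there is an open normal subgroup $H\subset\pi_1(X)$ on which every continuous representation $\rho\colon\pi_1(X_0)\to\GL_r(L)$ is trivial, for $L$ any finite or local field of characteristic $p$.
\end{theorem}
\begin{proof}
After enlarging $\F_q$, the curve section $C$ comes from a curve $C_0\subset X_0$. The map $\pi_1(C)\to\pi_1(X)$ is surjective by the Lefschetz theorem, so we may assume $X_0=C_0$. After enlarging $L$, we may assume $L=\F((t))$ with $\F_q\subset\F\subset k$.

By Lemmas~\ref{fixed} and~\ref{periodic}, one finite \'etale cover $Y\to C$ trivializes all stable bundles of degree zero and rank at most $r$ that are fixed by $V^{r!}$. The group $\pi_1(C)$ is topologically finitely generated. So we can choose $Y$ to correspond to a characteristic open subgroup $H_0$, which is then normal in $\pi_1(C_0)$.

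We first show that $H_0$ acts trivially on every irreducible $\rho$ of rank $r'\leq r$. Conjugate $\rho$ into $\GL_{r'}(\F[[t]])$ and put $R=k[[t]]$. Modulo $t^n$, the representation $\rho$ factors through the group of a Galois cover $Y_n\to C_0$. Descending $\Oh_{Y_n}\otimes_{\F_q}(R/t^n)^{r'}$ gives a bundle on $C\otimes R/t^n$. By Grothendieck's existence theorem these bundles come from a bundle $\cE$ on $C_R$. The $q$-Frobenius of $Y_n$ commutes with the Galois action, so $V\cE\simeq\cE$. Global functions on connected \'etale covers of $Y$ are constant. Passing to the limit over $n$, this gives
\begin{equation}\label{invariants}
H^0(Y_R,\cE)=(R^{r'})^{H_0}.
\end{equation}

Let $E$ be the geometric generic fiber of $\cE$. From $VE\simeq E$ we get $q\deg E=\deg E$ and $q\,\mu_{\max}(E)\leq\mu_{\max}(E)$. So $E$ is semistable of degree zero. Applying $V$ to a Jordan--H\"older filtration of $E$ gives a filtration of $E$ of the same length with quotients of degree zero. This is again a Jordan--H\"older filtration. Hence $V$ permutes the isomorphism classes of the stable factors, and $V^{r!}$ fixes each of them.

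By Lemma~\ref{fixed} the stable factors come from $k$, and so they are trivial on $Y$. In particular $E$ has a nonzero section on $Y$. By \eqref{invariants} and linear algebra, $H_0$ has a nonzero invariant vector in $L^{r'}$. As $H_0$ is normal and $\rho$ is irreducible, $H_0$ acts trivially.

For arbitrary $\rho$ of rank $r$, it follows that $\rho(H_0)$ is upper unitriangular in a suitable basis. The unitriangular group has a filtration of length $r-1$ whose quotients are abelian of exponent $p$. Define $H_{i+1}$ as the closure of $H_i^p[H_i,H_i]$. It is open, because $H_i$ is topologically finitely generated. Then $H=H_{r-1}$ works for all $\rho$.
\end{proof}

Following Moon and Taguchi, call a representation of $\pi_1(X_0)$ \emph{geometric} if $\pi_1(X)$ has the same image as $\pi_1(X_0)$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{dejong}, there are only finitely many continuous semisimple geometric representations $\pi_1(X_0)\to\GL_r(\Fbar)$ up to isomorphism.
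\end{corollary}
\begin{proof}
Their images have order at most $[\pi_1(X):H]$. Since $\pi_1(X_0)$ is topologically finitely generated, they all factor through one finite group.
\end{proof}

For $\ell\neq p$, de Jong showed that his conjecture implies the finite flatness of deformation rings \cite[Thm.~3.5]{dJ}. We adapt his argument to $\ell=p$.

\begin{theorem}\label{serre}
Let $C_0/\F_q$ have genus $g$, with $p\geq p_0(g,r)$.
\begin{itemize}
\item[i)] Let $\F$ be a finite field of characteristic $p$ and $\bar\rho\colon\pi_1(C_0)\to\GL_{r'}(\F)$, with $r'\leq r$, a continuous representation that is absolutely irreducible on $\pi_1(C)$. Let $R$ be its universal deformation ring with determinant the Teichm\"uller lift of $\det\bar\rho$. Then $R$ is a finite flat complete intersection over $W(\F)$.
\item[ii)] Every irreducible continuous $\bar\rho\colon\pi_1(C_0)\to\GL_r(\Fbar)$ lifts to a continuous representation of $\pi_1(C_0)$ over the integers of a finite extension of $\mathbb Q_p$. There is an everywhere unramified cuspidal automorphic representation of $\GL_r$ over $\F_q(C_0)$, with coefficients in $\bar{\mathbb Q}_p$, whose Hecke polynomials are integral and reduce to the characteristic polynomials of the Frobenius elements under $\bar\rho$.
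\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $\ad^0$ be the trace zero part of the adjoint representation. Since $p>r$ and $\bar\rho$ is absolutely irreducible on $\pi_1(C)$, we have $H^0(\pi_1(C),\ad^0)=0$. Also $H^2(\pi_1(C),\ad^0)=0$, because a proper curve over $k$ has \'etale $p$-cohomological dimension at most one. By Hochschild--Serre, $H^1$ and $H^2$ of $\pi_1(C_0)$ with values in $\ad^0$ are the invariants and the coinvariants of Frobenius on the finite-dimensional space $H^1(\pi_1(C),\ad^0)$. They therefore have the same dimension $d$. Obstruction theory (\cite{Maz}, \cite[\S3]{dJ}) gives a presentation
\[R\simeq W(\F)[[x_1,\dots,x_d]]/(f_1,\dots,f_d).\]
It suffices to show that $R/p$ is Artinian, since then $p,f_1,\dots,f_d$ is a regular sequence.

If $R/p$ is not Artinian, there is a local homomorphism $R\to\F'[[t]]$, with $\F'$ finite, whose image is not contained in $\F'$. Let $\rho$ be the corresponding deformation. By Theorem~\ref{dejong}, the group $G=\rho(\pi_1(C))$ is finite, and it acts absolutely irreducibly. For any $\gamma\in\pi_1(C_0)$, some power of $\rho(\gamma)$ centralizes $G$ and is therefore a scalar. As $\det\rho$ has finite order, so does $\rho(\gamma)$. Hence all traces of $\rho$ lie in $\F'$. But $R$ is topologically generated by traces \cite{Maz}, which is a contradiction.

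(ii) The quotient $\pi_1(C_0)/\pi_1(C)$ is procyclic. By Clifford theory, $\bar\rho$ is induced from a representation of some $\pi_1(C_0\otimes\F_{q^e})$ that is irreducible on $\pi_1(C)$. Lift the latter by (i) and induce. We obtain a lift of $\bar\rho$, which is absolutely irreducible and has determinant of finite order.

By \cite[Thm.~2.1]{Cre} this lift corresponds to an irreducible convergent unit-root $F$-isocrystal on $C_0$, which is overconvergent because $C_0$ is proper. Abe's correspondence \cite[Thm.~4.2.2]{Abe} attaches to it a cuspidal representation. This representation is unramified everywhere, and its Hecke eigenvalues are the Frobenius eigenvalues of the isocrystal.
\end{proof}

\end{document}
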